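\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\inn}{^{\mathrm{in}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\title{The growth rate of the Roberts dynamo\\ at large magnetic Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how quickly a magnetic field can grow in the steady cellular flow of G.~O.~Roberts when the magnetic diffusivity $\eps$ is small. In 1987 Soward predicted, by matched asymptotics, that the largest growth rate has order $\log|\log\eps|/|\log\eps|$. We prove this law, with leading constant one and two further terms. We also show that the fastest mode has vertical wavenumber asymptotic to $(\eps|\log\eps|)^{-1/2}$.

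The proof follows noisy trajectories along the cell boundaries from one saddle to the next, as Hairer, Iyer, Koralov, Novikov and Pajor-Gyulai did for passive tracers. For a magnetic field, the rare trajectories that linger near a saddle carry most of the flux. This reduces the eigenvalue problem to the characteristic equation of a scalar \emph{delay equation}.
\end{abstract}

\section{Introduction}

This paper is about the rate at which a steady cellular flow amplifies a weakly diffusing magnetic field. The flow we consider was introduced by Roberts~\cite{Rob72}. It is one of the basic examples of dynamo theory, and serves as a model for the Karlsruhe dynamo experiment~\cite{PR02}. Our starting point is the formal analysis of Soward~\cite{Sow87}, according to which this flow is \emph{almost} a fast dynamo: its growth rate vanishes with the diffusivity, but only logarithmically.

The magnetic field solves the induction equation
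\begin{equation}\label{induction}
 \partial_tB+u\cdot\nabla B-B\cdot\nabla u=\eps\Delta B,\qquad \nabla\cdot B=0,
\end{equation}
on $(\R/2\pi\mathbb Z)^3$, where $1/\eps$ is the magnetic Reynolds number. In coordinates $(x,y,z)$, the velocity is
\begin{equation}\label{flow}
 u=(v,w(H)),\qquad v=(\partial_yH,-\partial_xH),\qquad H(x,y)=\sin x\sin y .
\end{equation}
Here $w$ is any smooth real function with $w(0)=0$ and $K:=w'(0)>0$. The Roberts flow is the case $w(H)=KH$. For $K=\sqrt2$ it is a Beltrami field, namely an integrable ABC flow in rotated and rescaled coordinates.

Let $\gamma(\eps)$ be the largest real part of an eigenvalue of~\eqref{induction}. Since $u$ is smooth and has zero topological entropy, $\limsup_{\eps\to0}\gamma(\eps)\le0$ by the theorem of Klapper and Young~\cite{KY95}. That argument gives no rate. To our knowledge, neither the upper nor the lower bound predicted by Soward has been proved. We establish both.

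\begin{theorem}\label{thmRate}
Let $\ell=\log(1/\eps)$. As $\eps\to0$,
\begin{equation}\label{rate}
 \gamma(\eps)=\frac1\ell\Big(\log\ell-2\log\log\ell+\log\frac{2K^2}{\pi e}+o(1)\Big).
\end{equation}
Any vertical wavenumber $k$ at which this rate is attained satisfies $|k|=(1+o(1))(\eps\ell)^{-1/2}$.
\end{theorem}

Thus a real analytic steady flow without any chaos can have a growth rate larger than every positive power of $\eps$. The leading term does not even depend on the vertical velocity.

Theorem~\ref{thmRate} follows from a dispersion relation for each wavenumber (Theorem~\ref{thmMain}). Put $T=\ell/2$ and $\kappa=Kk\sqrt\eps$. Roughly stated, when $\kappa T$ is large, the leading eigenvalue with wavenumber $k$ is $P-\eps k^2$, where
\begin{equation}\label{dispersion}
 Pe^{PT}\approx\sqrt{2/\pi}\,\kappa\,e^{-\pi^2\kappa^2/6}.
\end{equation}
The picture behind~\eqref{dispersion} is the following. Each saddle of $H$ stores a sheet of magnetic flux along its unstable manifold. As this sheet is drawn along a cell boundary, diffusion and vertical shear together create a weak field \emph{across} the boundary. The next saddle needs time $T$ to turn that field into stored flux of its own. Up to the factor $e^{-\eps k^2t}$, the flux therefore obeys an equation of the form $\Phi'(t)=\mathrm{const}\cdot\Phi(t-T)$, and~\eqref{dispersion} is its characteristic equation.

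To make this rigorous we borrow the central idea of Hairer, Iyer, Koralov, Novikov and Pajor-Gyulai~\cite{HIKNP18}, which builds on work of Koralov~\cite{Kor04}. They study a tracer in a cellular flow before the diffusive time scale, and show that transport is decided in a thin layer around the separatrix. There a trajectory is cut into successive passages between saddles. The value of $H$ diffuses along the heteroclinic orbits, and the saddles contribute logarithmic waiting times. Eliminating the trapped part of the motion leaves an equation with memory, in their case a time fractional heat equation.

We use the same decomposition, and the memory now takes the form of a delay. Two new difficulties arise. First, each trajectory is weighted by its Jacobian, which is unbounded, so convergence in law is of no use. Second, estimating these weights by their absolute values overestimates $\gamma(\eps)$ by a factor of two and cannot produce an eigenvalue. We handle the first with an explicit approximate martingale. For the second we track $B\cdot\nabla H$, which the saddles do not amplify.

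\subsection*{Plan of the paper}
Section~\ref{secReview} surveys earlier work and is not needed later. In Section~\ref{secMain} we state the dispersion relation and deduce Theorem~\ref{thmRate}. In Section~\ref{secProof} we prove the dispersion relation, assuming a localization lemma and two propositions. These are proved in Section~\ref{secSaddle}, on cell interiors and saddles, and Section~\ref{secEdge}, on heteroclinic orbits. Appendix~\ref{secFormal} contains a formal comparison with the $\alpha$-effect.

\section{Earlier results on dynamo action at small diffusivity}\label{secReview}

\subsection{Mean fields: Growth on long vertical scales}
Roberts~\cite{Rob72} showed that his flow amplifies fields that vary slowly in $z$. The growth rate is approximately $\alpha k$, with $\alpha$ determined by a cell problem. Childress~\cite{Chi79} found by boundary layer analysis that $\alpha$ has order $\sqrt\eps$, and Soward~\cite{Sow87} computed the constant. To obtain faster growth, one has to let $k$ diverge as $\eps\to0$.

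\subsection{Matched asymptotics: Growth on short vertical scales}
This is the regime of~\cite{Sow87}; see also~\cite[Chapter~5]{CG95}. Soward couples diffusion equations along the cell boundaries through conditions at the corners, which record the delay and the vertical phase shift. He obtains the orders $\log\ell/\ell$ for the growth rate and $(\eps\ell)^{-1/2}$ for the wavenumber. Computations of Plunian and R\"adler~\cite{PR02} support both.

Propositions~\ref{ppnSaddle} and~\ref{ppnEdge} below are rigorous counterparts of this boundary layer picture, and we claim no priority for the formal asymptotics. What we add is a proof that the predicted eigenvalue exists, and that no other mode, of any frequency or location, grows faster.

\subsection{Rigorous results: Slow and fast dynamos}
Navarro-Fern\'andez and Villringer~\cite{NV25} constructed modes with growth rate of order $\eps^{1/3}$ for smooth helical flows with circular streamlines. These modes concentrate on a regular stream surface. Fast dynamos, whose growth rate stays positive as $\eps\to0$, have recently been constructed on the torus. Coti Zelati, Sorella and Villringer gave a time periodic Lipschitz example~\cite{CSV26a} and a smooth steady one~\cite{CSV26b}, and Rowan~\cite{Row26} gave a smooth random one. Niebel's example~\cite{Nie26} has zero entropy, and hence limited regularity. The velocity fields in these four works are designed for the purpose, and the results do not apply to~\eqref{flow}.

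\section{Main results: A dispersion relation on logarithmic time scales}\label{secMain}

\subsection{The eigenvalue problem on the plane}
Substitute $B=e^{(P-\eps k^2)t+ikz}(b,b_3)$ in~\eqref{induction}, where $b=(b_1,b_2)$ and $b_3$ depend only on $(x,y)$. The horizontal part satisfies the closed system
\begin{equation}\label{eig}
 \mathcal L_Pb:=\big(P+v\cdot\nabla+ikw(H)-A-\eps\Delta\big)b=0,
 \qquad A=Dv=\begin{pmatrix}\lambda&-H\\ H&-\lambda\end{pmatrix},
\end{equation}
where $\lambda=\cos x\cos y$. The operator norm of $A$ is $|\lambda|+|H|\le1$.

If a mode of~\eqref{induction} grows, then $b\ne0$, since otherwise $b_3$ would be a passive scalar. Conversely, let $k\neq 0$ be an integer and let $b$ be a periodic solution of~\eqref{eig}. Taking the divergence of~\eqref{eig} shows that $b_3=(i/k)\nabla\cdot b$ completes $b$ to a divergence free mode of~\eqref{induction}. By complex conjugation we may assume $k\ge0$. The energy identity gives $\re P\le1$, so only $k\le\eps^{-1/2}$ can produce growth.

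Define
\begin{equation}\label{params}
 T=\tfrac12\log(1/\eps),\qquad \kappa=Kk\sqrt\eps,\qquad
 \nu=\sqrt{2/\pi}\,\kappa\,e^{-\pi^2\kappa^2/6}\,T,
\end{equation}
and let $\mu=\mu(\nu)\ge0$ be the solution of $\mu e^\mu=\nu$.

\begin{theorem}\label{thmMain}
There are positive constants $\eps_0,\nu_0,C$, depending only on $w$, such that the following hold for all $\eps\le\eps_0$ and all real $k\in[0,\eps^{-1/2}]$.
\begin{enumerate}
\item[(a)] Suppose $\nu\ge\nu_0$, and put $\omega=e^{-\mu}+(\log T)^3/T$. Then~\eqref{eig} has a nonzero $2\pi$-periodic solution for some $P$ with $|PT-\mu|\le C\omega$. It has no nonzero bounded solution on $\R^2$ if $T\re P\ge\mu+C\omega$.
\item[(b)] Suppose $\nu\le\nu_0$. Then~\eqref{eig} has no nonzero bounded solution on $\R^2$ if $T\re P\ge C$.
\end{enumerate}
\end{theorem}

The upper bounds cover all bounded solutions. Hence~\eqref{rate} is unchanged if the magnetic field is allowed periods that are multiples of those of the flow.

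\subsection{The fastest growing mode}

\begin{proof}[Proof of Theorem~\ref{thmRate}]
Put $\theta=\eps k^2T$ and $\nu_1=K\sqrt{2T/\pi}$, so that
\[
 \nu=\nu_1\sqrt\theta\,e^{-\pi^2K^2\theta/(6T)} .
\]
Let $\gamma_k$ be the largest value of $\re P-\eps k^2$ among the periodic eigenvalues of~\eqref{eig}. Recall that $\mu(\nu)=\log\nu-\log\log\nu+o(1)$ as $\nu\to\infty$. Theorem~\ref{thmMain}(a) therefore gives
\begin{equation}\label{profile}
 T\gamma_k=\mu(\nu_1)+\tfrac12\log\theta-\theta+o(1),
\end{equation}
uniformly for $\theta$ in compact subsets of $(0,\infty)$.

For every $k\le\eps^{-1/2}$, the two parts of Theorem~\ref{thmMain} give $T\gamma_k\le\mu(\nu_1\sqrt\theta)-\theta+C$. For $\theta\ge1$ this is at most $\mu(\nu_1)+\frac12\log\theta-\theta+C$. For $\theta\le\theta_0$, with $\theta_0$ fixed, it is at most $\mu(\nu_1)+\frac12\log\theta_0+C+o(1)$. So the maximum over $k$ is attained in a fixed compact range of $\theta$.

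On that range the spacing of the values of $\theta$ given by integers $k$ tends to zero. By~\eqref{profile}, every maximizer has $\theta\to1/2$, that is $\eps k^2\ell\to1$, and
\[
 \ell\gamma(\eps)=2\mu(\nu_1)-\log2-1+o(1).
\]
Since $\nu_1^2=K^2\ell/\pi$, this is~\eqref{rate}.
\end{proof}

\section{Proof of Theorem~\ref{thmMain}}\label{secProof}

From now on $\eps$ is small and $0\le k\le\eps^{-1/2}$, so that $\kappa\le K$. Constants depend only on $w$. We write $\jb\xi=1+|\xi|$ and
\begin{gather*}
 a=\sqrt\eps=e^{-T},\qquad L=(\log T)^2,\qquad \delta=2\arctan e^{-L},\qquad s=\sin\delta=\sech L,\\
 r=T^{-10},\qquad \vartheta=(\log T)^3/T .
\end{gather*}
The length $\delta$ is smaller than every power of $1/T$ and larger than every positive power of $a$. We use $\eta$ for any quantity of the form $\delta T^C$. The notation $O(a^c)$ refers to some $c>0$, and absorbs powers of $T$ and $1/\delta$.

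\medskip\noindent\emph{Edges and profiles.}
We call the heteroclinic orbits of $v$ \emph{edges}. The edge $e_0=(0,\pi)\times\{0\}$ leaves the saddle at the origin. The two edges arriving there are $e_+=\{0\}\times(0,\pi)$ and $e_-=-e_+$.

Let $\mathcal S$ be the group of orientation preserving isometries of $\R^2$ that preserve $H$. The pullback $S^*b=(DS)^{-1}b\circ S$ by $S\in\mathcal S$ commutes with $\mathcal L_P$. For each edge $e$ there is exactly one $S_e\in\mathcal S$ taking $e_0$ to $e$. For instance, $S_{e_\pm}(x,y)=\pm(y,\pi-x)$.

The \emph{entry section} of $e_0$ is $\{\delta\}\times[-\delta,\delta]$, and its \emph{exit section} is $\{\pi-\delta\}\times[-2\delta,2\delta]$. On these we define the profiles of a field $b$ by
\begin{equation}\label{profiles}
\begin{aligned}
 b(\delta,a\xi/s)&=\big(s\beta\inn(\xi),\ a\,m\inn(\xi)/s\big),&\qquad n\inn&=m\inn+\xi\beta\inn,\\
 b(\pi-\delta,a\xi/s)&=\big(s\beta(\xi),\ a\,m(\xi)/s\big),& n&=m-\xi\beta .
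\end{aligned}
\end{equation}
The profiles are extended by zero to $\xi\in\R$. To leading order, $\xi=H/a$, and $n\inn$ and $n$ are the values of $b\cdot\nabla H/a$. We write $\beta_e,m_e,n_e$ for the exit profiles of $S_e^*b$.

\medskip\noindent\emph{A forced problem.}
We shall detect the eigenvalue as a singularity of the response to a source. Choose smooth functions $\rho_1,\rho_2\ge0$ such that $\rho_1$ is supported in $(1,2)$ with integral one, and $\rho_2$ is supported in $(-2,2)$ and equals one on $[-1,1]$. Near $e_0$ put
\[
 F(x,y)=\Big(0,\ \frac a{\sin x}\,\rho_1\big(L-\log\tan\tfrac x2\big)\,\rho_2\big(y/\sqrt a\big)\Big).
\]
If $DS$ is the rotation by the angle $\theta$, let $\chi(S)=e^{-i\theta}$. This is a character of $\mathcal S$, and $\chi(S_{e_\pm})=\pm i$. Extend $F$ to the other edges by requiring $S^*F=\chi(S)F$, and set it to zero elsewhere. Then $F$ is smooth and periodic, and vanishes on $[-2\delta,2\delta]^2$.

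The following assumptions remain in force until the end of Section~\ref{secEdge}. The field $b$ is a bounded solution of
\begin{equation}\label{forced}
 \mathcal L_Pb=\iota F,\qquad \iota\in\{0,1\},
\end{equation}
and $p$ is a number with $1\le pT\le2\log T$ and $\re P\ge p$. If $\iota=1$, we also assume that $S^*b=\chi(S)b$ for all $S\in\mathcal S$, and that
\begin{equation}\label{R}
 \re P=p,\qquad |\im P|\le1/T .
\end{equation}
If $\iota=0$, there is no restriction on $\im P$. Set $q=e^{-pT}$ and
\[
 M=\iota+\sup_{e,\xi}\Big(|\beta_e(\xi)|+\frac{|n_e(\xi)|}{\jb\xi}\Big),\qquad
 N=\iota+\sup_{e,\xi}\frac{|n_e(\xi)|}{\jb\xi^2},\qquad
 N_0=\sup_e|n_e(0)| .
\]
These are finite, and $N_0\le N\le M$. We state our estimates for $e_0$. They transfer to any edge $e$ on replacing $b$ by $\chi(S_e)^{-1}S_e^*b$.

The first result says that the exit profiles control the whole field.

\begin{lemma}\label{lmaSup}
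We have $\|b\|_\infty\le a^{-3}M$. On $\{|H|\ge a^{1/10}\}$ we have $|b|\le a^{10}M$.
\end{lemma}

The next describes the field leaving a saddle. Its main part is a thin sheet, with flux
\[
 \Phi=\int_{-r}^r\beta\inn(\xi)\,d\xi .
\]

\begin{proposition}\label{ppnSaddle}
There is a function $\Psi\ge0$ with
\begin{equation}\label{Psi}
 \Psi\le CT/\delta,\qquad \Psi(\xi)\le2|\xi|^{p-1}\ \text{ for }|\xi|\ge r,\qquad \int_{-r}^r\Psi\le3/p,
\end{equation}
such that on the entry section
\begin{align}
 |\beta\inn(\xi)|&\le Cq\jb\xi^pM+CqN\Psi(\xi)\mathbf 1_{|\xi|\le1}+\eta M\big(1+\Psi(\xi)\big),\label{S1}\\
 |n\inn(\xi)|&\le Cq\jb\xi^p\min\big\{\jb\xi M,\jb\xi^2N\big\}+\eta M\big(\jb\xi+\Psi(\xi)\big).\label{S2}
\end{align}
Moreover, with $V=\sup_e\sup_{|\xi|\le2r}|n_e(\xi)-n_e(0)|$,
\begin{equation}\label{S3}
 \Phi=Q_+n_{e_+}(0)-Q_-n_{e_-}(0)+O\big(qV/p+rM\big).
\end{equation}
Here $|Q_+|+|Q_-|\le(2+C\vartheta)q/p$. Under~\eqref{R}, $Q_++Q_-=(2+O(\vartheta))e^{-PT}/P$.
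\end{proposition}

The third result describes transport along an edge. Let
\[
 g(\xi)=(8\pi)^{-1/2}\exp\big(-\xi^2/8-\pi^2\kappa^2/6\big).
\]

\begin{proposition}\label{ppnEdge}
There are a number $\zeta$ with $|\zeta|\le1$ and a function $f$ with $|f|\le C$ such that, for $|\xi|\le T^{10}$,
\begin{equation}\label{E1}
 \beta=\cK\beta\inn+O(rM),\qquad n=\cK\big(n\inn-2i\kappa\beta\inn\big)+\iota f+O(rM),
\end{equation}
where
\[
 \cK\varphi(\xi)=\zeta\int_\R g(\xi-\xi')\,e^{-i\kappa L(\xi+\xi')}\varphi(\xi')\,d\xi' .
\]
Under~\eqref{R}, $\zeta=1+O(\vartheta)$, and $f(\xi)=1+O(\vartheta)$ for $|\xi|\le2r$. For $|\xi|\ge T^{10}$,
\begin{equation}\label{E2}
 |\beta(\xi)|+|n(\xi)|/\jb\xi\le C\big(q^{1/10}+r\big)M+C\iota .
\end{equation}
\end{proposition}

Together these yield an approximately closed equation for the numbers $n_e(0)$. Define
\[
 h(P)=\frac{\nu e^{-PT}}{PT}.
\]

\begin{lemma}\label{lmaRenewal}
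There is $q_0>0$ such that, if $q\le q_0$ and $h(p)\le10$, then $M\le CT(N_0+\iota)$ and
\begin{equation}\label{renewal}
 n(0)=-i\alpha_+n_{e_+}(0)+i\alpha_-n_{e_-}(0)+\iota+O\big((q+\vartheta)(N_0+\iota)\big).
\end{equation}
Here $|\alpha_+|+|\alpha_-|\le h(p)+C\vartheta$. Under~\eqref{R}, $\alpha_++\alpha_-=h(P)+O(\vartheta)$.
\end{lemma}

We first show how the theorem follows from this lemma.

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Suppose $\nu\ge\nu_0$, with $\nu_0$ large. If $|pT-\mu|\le1$, then $p$ is admissible, Lemma~\ref{lmaRenewal} applies, and $q+\vartheta\le3\omega$. Put $\varrho=C_1\omega$. We choose $C_1$ so large that the error in~\eqref{renewal} and the $O(\vartheta)$ errors in $\alpha_\pm$ together contribute at most $\varrho(N_0+\iota)/10$. We then increase $\nu_0$ and decrease $\eps_0$ so that $\varrho$ is small.

For the upper bound, let $pT=\mu+\varrho$, and let $b$ be a bounded solution of~\eqref{eig} with $\re P\ge p$. Then $h(p)\le e^{-\varrho}$. Applying~\eqref{renewal} to every edge, with $\iota=0$, gives
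\[
 N_0\le\big(e^{-\varrho}+\varrho/10\big)N_0 .
\]
Hence $N_0=0$, so $M=0$, and $b=0$ by Lemma~\ref{lmaSup}.

For existence, suppose that the closed disc $|PT-\mu|\le\varrho$ contains no periodic eigenvalue. By the Fredholm alternative, $\mathcal L_Pb=F$ then has a unique periodic solution, which is holomorphic in $P$ near the disc. Uniqueness implies $S^*b=\chi(S)b$. Write $U(P)=n(0)$, so that $n_{e_\pm}(0)=\pm iU(P)$ and $N_0=|U(P)|$. Condition~\eqref{R} holds on the disc with $p=\re P$. Thus~\eqref{renewal} gives
\begin{equation}\label{U}
 \big|(1-h(P))U(P)-1\big|\le\frac\varrho{10}\big(|U(P)|+1\big).
\end{equation}
Now $1-h(P)=(1+1/\mu)(PT-\mu)+O(\varrho^2)$. On the boundary circle we therefore have $|1-h|\ge\varrho/2$, and~\eqref{U} gives $|U|\le3/\varrho$ there. By the maximum principle the same bound holds at the centre. But $h=1$ at the centre, so~\eqref{U} gives $1\le(3+\varrho)/10$. This contradiction proves~(a).

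For~(b), take $pT$ to be a constant so large that $h(p)\le1/2$ for all $\nu\le\nu_0$ and $q$ is small. Then~\eqref{renewal} gives $N_0\le\frac34N_0$, and again $b=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmaRenewal}]
Let $|\xi|\le T^{10}$, so that $\jb\xi^p\le2$. We split the integral defining $\cK\beta\inn$ at $|\xi'|=r$.

The kernel of $\cK$ is Lipschitz with constant $CL$, and $\int_{-r}^r|\beta\inn|\le CTM$ by~\eqref{Psi} and~\eqref{S1}. In the inner part we may therefore freeze the kernel at $\xi'=0$, with error $O(T^{-8}M)$. In the outer part we use~\eqref{S1} and $\int_{r\le|\xi'|\le1}\Psi\le C\log T$. We bound $\cK n\inn$ by~\eqref{S2}. With $\widetilde g(\xi)=\zeta g(\xi)e^{-i\kappa L\xi}$, the relations~\eqref{E1} become
\begin{align}
 \beta(\xi)&=\widetilde g(\xi)\Phi+O\big(qM+qN\log T+T^{-8}M\big),\label{beta}\\
 n(\xi)&=-2i\kappa\widetilde g(\xi)\Phi+\iota f(\xi)+O\big(\kappa qM+\kappa qN\log T\big)\notag\\
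 &\qquad+O\big(q\min\{\jb\xi M,\jb\xi^2N\}+T^{-8}\jb\xi M\big).\label{n}
\end{align}

By~\eqref{S3}, $|\Phi|\le C(qN/p+rM)$. Also $\log T\le1/p$. Combining~\eqref{beta}, \eqref{n} and~\eqref{E2} on all edges gives
\[
 M\le CqN/p+C\big(q^{1/10}+T^{-8}\big)M+C\iota .
\]
If $q_0$ is small, it follows that
\begin{equation}\label{MN}
 M\le C(qN/p+\iota)\le CTN .
\end{equation}

The hypothesis $h(p)\le10$ implies $\kappa q/p\le C$. Hence $\kappa M\le CN$ and $\kappa q\log T\le Cp\log T\le C\vartheta$. So~\eqref{n} simplifies to
\begin{equation}\label{n2}
 n(\xi)=-2i\kappa\widetilde g(\xi)\Phi+\iota f(\xi)+O\big((q+\vartheta)\jb\xi^2N\big),\qquad|\xi|\le T^{10}.
\end{equation}

The modulus of the first term on the right is largest at $\xi=0$. There it is at most $N_0+C\iota+C(q+\vartheta)N$, by~\eqref{n2} itself. For $|\xi|\ge T^{10}$ we have $|n(\xi)|/\jb\xi^2\le rM\le C\vartheta N$. Thus $N\le N_0+C\iota+C(q+\vartheta)N$. Decreasing $q_0$, we obtain $N\le C(N_0+\iota)$. Together with~\eqref{MN}, this proves the bound on $M$.

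Next, $\kappa|\Phi|\le CN$, and $\widetilde g$ is Lipschitz with constant $CL$. So~\eqref{n2} gives $V\le C(q+\vartheta)N$. Finally, insert~\eqref{S3} in~\eqref{n2} at $\xi=0$. This gives~\eqref{renewal} with $\alpha_\pm=2\kappa g(0)\zeta Q_\pm$. The claims about $\alpha_\pm$ follow from $4\kappa g(0)=\nu/T$.
\end{proof}

\section{The field in the cell interiors and near the saddles}\label{secSaddle}

Here we prove Lemma~\ref{lmaSup} and Proposition~\ref{ppnSaddle}. We use the classical stochastic representation of the induction equation; see for instance~\cite{MRS85}. Let $W$ be a planar Brownian motion, and define $Z=(X,Y)$, $J$ and $\Theta$ by
\begin{gather*}
 dZ_t=-v(Z_t)\,dt+\sqrt2\,a\,dW_t,\qquad \dot J_t=J_tA(Z_t),\quad J_0=\mathrm{Id},\\
 \Theta_t=\exp\Big(-Pt-ik\int_0^tw(H(Z_{t'}))\,dt'\Big).
\end{gather*}
By It\^o's formula and~\eqref{forced}, for every bounded stopping time $\tau$,
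\begin{equation}\label{FK}
 b(Z_0)=\E\Big[\Theta_\tau J_\tau b(Z_\tau)+\iota\int_0^\tau\Theta_tJ_tF(Z_t)\,dt\Big].
\end{equation}
We have $|\Theta_t|\le e^{-pt}$ and $\|J_t\|\le e^t$, and we only use~\eqref{FK} with $\tau\le T^4$. The event
\[
 \cG=\Big\{\sup_{t\le T^4}|W_t|\le T^5\Big\}
\]
fails with probability at most $Ce^{-T^6/4}$. Its complement therefore contributes at most $e^{-T^5}(\|b\|_\infty+\iota)$ to~\eqref{FK}.

Let $\phi_t$ be the flow of $v$, and put $\widetilde Z=Z-\sqrt2aW$. On $\cG$, for $t\le T^4$ and any point $z'\in\R^2$,
\begin{align}
 |Z_t-\phi_{-t}(z')|&\le e^t\big(|Z_0-z'|+CaT^5\big),\label{tube}\\
 |H(Z_t)-H(Z_0)|&\le CaT^5(1+t)\Big(\sup_{t'\le t}|\nabla H(Z_{t'})|+aT^5\Big).\label{Hdrift}
\end{align}
The first bound is Gronwall's inequality. The second follows from $v\cdot\nabla H=0$, which gives $\frac d{dt}H(\widetilde Z)=-\nabla H(\widetilde Z)\cdot(v(Z)-v(\widetilde Z))$.

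\subsection{The weighted exit time from a saddle}
The typical exit from a saddle is described in~\cite{Kif81,Bak11}. We need an exponential moment of the exit time that is barely finite, and so is dominated by atypical paths.

Let $\mathcal N$ be a standard normal variable. For $|P'|\le1/2$ with $p'=\re P'\ge1/(2T)$, define the even function
\[
 \psi_{P'}(y)=\E|y+\mathcal N|^{P'-1}.
\]
The function $|y|^{P'-1}$ is homogeneous of degree $P'-1$. Convolving Euler's identity with the Gaussian density gives
\begin{equation}\label{ode}
 \psi_{P'}''+y\psi_{P'}'=(P'-1)\psi_{P'} .
\end{equation}
Now split $|y|^{P'-1}$, using a smooth cutoff, into a part supported in $[-1,1]$, whose $L^1$ norm is at most $CT$, and a smooth remainder. This shows that
\begin{equation}\label{psibounds}
\begin{gathered}
 \psi_{p'}(y)\ge C^{-1}\jb y^{p'-1},\qquad |\psi_{P'}(y)|+|y\psi_{P'}'(y)|\le CT\jb y^{p'-1},\\
 \psi_{P'}(y)=|y|^{P'-1}\big(1+O(Ty^{-2})\big)\quad\text{for }|y|\ge1 .
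\end{gathered}
\end{equation}

\begin{lemma}\label{lmaExit}
Let $Z_0\in[-\delta,\delta]^2$, let $\tau$ be the first time that $|Y|=\delta$, and let $\cG'=\cG\cap\{\tau<T^4\}$. On $\cG$, for $t\le\tau\wedge T^4$,
\begin{equation}\label{XY}
 |X_t|<2\delta,\qquad Y_t=(1+O(\eta))\,e^t\big(Y_0+O(aT^5)\big).
\end{equation}
Moreover,
\begin{equation}\label{FKbox}
 b(Z_0)=\E\big[\Theta_\tau J_\tau b(Z_\tau);\cG'\big]+O\big(e^{-T^2}(\|b\|_\infty+\iota)\big).
\end{equation}
Finally, for $P'=p$, and also for $P'=P$ under~\eqref{R},
\begin{equation}\label{moment}
 \psi_{P'}(\delta/a)\,\E\big[e^{(1-P')\tau};\cG'\big]=\psi_{P'}(Y_0/a)+O(\eta)\,\psi_p(Y_0/a).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_1$ be the minimum of $\tau$, $T^4$ and the first time that $|X|=2\delta$. Up to time $\tau_1$,
\[
 dX=-\lambda_1X\,dt+\sqrt2a\,dW^1,\qquad dY=\lambda_2Y\,dt+\sqrt2a\,dW^2,
\]
where $\lambda_1,\lambda_2$ are continuous processes equal to $1+O(\delta^2)$. Variation of constants, followed by an integration by parts in the noise term, gives~\eqref{XY}. In particular $\tau_1=\tau\wedge T^4$ on $\cG$.

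By~\eqref{ode} and~\eqref{psibounds}, the drift of $e^{(1-P')t}\psi_{P'}(Y_t/a)$ before $\tau_1$ is bounded in modulus by $C\delta^2Te^{(1-p')t}\psi_{p'}(Y_t/a)$. We apply this first with $P'=p'$ and Gronwall's inequality, and then with general $P'$. The result is
\begin{equation}\label{mart}
 \E\big[e^{(1-P')\tau_1}\psi_{P'}(Y_{\tau_1}/a)\big]=\psi_{P'}(Y_0/a)+O(\eta)\,\psi_{p'}(Y_0/a).
\end{equation}

For $|y|\le\delta/a$ we have $a/C\le\psi_{p'}(y)\le CT$. Taking $P'=p/2$ in~\eqref{mart} therefore gives
\[
 \E\big[e^{(1-p)\tau_1};\tau_1=T^4\big]\le CTa^{-1}e^{-pT^4/2}\le e^{-2T^2}.
\]
So the event $\{\tau_1=T^4\}$, like the complement of $\cG$, can be discarded both in~\eqref{mart} and in~\eqref{FK} at time $\tau_1$. Since $F(Z_t)=0$ up to $\tau_1$, we obtain~\eqref{FKbox} and~\eqref{moment}.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Lemma~\ref{lmaSup}]
We first show that
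\begin{equation}\label{interior}
 |b(Z_0)|\le e^{-T^2}(\|b\|_\infty+\iota)\qquad\text{if }H_0:=|H(Z_0)|\ge a^{1/10}.
\end{equation}
On the deterministic orbit through $Z_0$ we have $\dot x^2=\sin^2x-H_0^2$. Its period is therefore
\[
 \Pi(H_0)=4\int_0^{\pi/2}\big(\cos^2\theta+H_0^2\sin^2\theta\big)^{-1/2}d\theta .
\]
It satisfies $2\pi\le\Pi\le4\log(1/H_0)+C$ and $|\Pi'|\le C/H_0$. During one period, $\|D\phi_t\|\le e^\Pi\le CH_0^{-4}$. Differentiate the identity $\phi_{t+j\Pi(|H(z')|)}(z')=\phi_t(z')$, $j\in\mathbb Z$, with respect to $z'$. This gives $\|D\phi_t\|\le C(1+|t|)H_0^{-4}$ along the orbit, for all $t$. For $|t|\le T^4$ this is at most $\Gamma:=CT^4a^{-2/5}$.

On $\cG$, the difference $E_t=\widetilde Z_t-\phi_{-t}(Z_0)$ solves
\[
 \dot E=-A(\phi_{-t}(Z_0))E+O\big(aT^5+|E|^2\big),\qquad E_0=0 .
\]
Duhamel's formula gives $\sup|E|\le C\Gamma T^4(aT^5+\sup|E|^2)$ on every initial subinterval of $[0,T^4]$. By continuity, $|Z_t-\phi_{-t}(Z_0)|\le CT^{13}a^{3/5}$ for $t\le T^4$. In particular the path avoids the support of $F$.

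The equation for $J$ is now a perturbation of $\dot J=JA(\phi_{-t}(Z_0))$, whose propagators have norm at most $\Gamma$. By Gronwall's inequality,
\[
 \|J_t\|\le\Gamma\exp\big(C\Gamma T^{17}a^{3/5}\big)\le2\Gamma .
\]
Since $|\Theta_{T^4}|\le e^{-T^3}$, formula~\eqref{FK} with $\tau=T^4$ proves~\eqref{interior}.

Next, $|b|\le CM$ on all exit sections, by~\eqref{profiles}. The sections of $e_\pm$ are the segments $[-2\delta,2\delta]\times\{\pm\delta\}$. Lemma~\ref{lmaExit} and~\eqref{psibounds} therefore give
\[
 |b|\le CTa^{-1}M+Ce^{-T^2}(\|b\|_\infty+\iota)
\]
on $[-\delta,\delta]^2$. The same bound holds on the corresponding square around every saddle.

Up to symmetry, each remaining point has $\delta\le x\le\pi-\delta$ and $|y|\le Ca^{1/10}/\delta$. By~\eqref{tube} with $z'=(x,0)$, on $\cG$ the process reaches the entry section of $e_0$ before time $2L+1$. Using~\eqref{FK} up to that time loses only a factor $Ce^{2L}\le C\delta^{-2}$. Altogether,
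\[
 \|b\|_\infty\le a^{-2}M+e^{-T^2/2}\|b\|_\infty .
\]
This proves the first claim, and~\eqref{interior} then gives the second.
\end{proof}

From now on, all contributions of discarded events in~\eqref{FK} are $O(a^{10}M)$.

\subsection{The flux leaving a saddle}

\begin{proof}[Proof of Proposition~\ref{ppnSaddle}]
Start from $Z_0=(\delta,a\xi/s)$, and work on the event $\cG'$ of Lemma~\ref{lmaExit}. Define
\[
 \sigma=\sgn Y_\tau,\qquad \xi'=\sigma sX_\tau/a,\qquad \Lambda=ae^\tau/s^2 .
\]
Then $Z_\tau$ is the point with coordinate $\xi'$ on the exit section of $e_\sigma$. Write $\beta_\sigma,m_\sigma,n_\sigma$ for the profiles of $e_\sigma$ evaluated at $\xi'$. By the formula for $S_{e_\pm}$,
\begin{equation}\label{exitdata}
 b(Z_\tau)=\sigma\big(a\,m_\sigma/s,\ -s\beta_\sigma\big),\qquad m_\sigma=n_\sigma+\xi'\beta_\sigma .
\end{equation}

\emph{Step 1: pathwise estimates.}
Up to time $\tau$ we have $|\nabla H(Z_t)|\le C\delta$. So~\eqref{Hdrift} gives
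\begin{equation}\label{xiprime}
 H(Z_t)/a=\xi+O(\eta\jb\xi),\qquad \xi'=\xi+O(\eta\jb\xi).
\end{equation}
Evaluating~\eqref{XY} at $t=\tau$ gives $1=(1+O(\eta))\Lambda(\sigma\xi+O(\eta))$. Consequently,
\begin{equation}\label{Lambda}
 \sigma\Lambda\xi=1+O(\eta(1+\Lambda)),\qquad \Lambda^{-1}=\sigma\xi+O(\eta\jb\xi),\qquad \jb\xi\Lambda\le C(1+\Lambda).
\end{equation}
Since $s^{-2p}=1+O(\vartheta)$, we also get
\begin{equation}\label{Theta}
 |\Theta_\tau|\le e^{-p\tau}=(a/s^2)^p\Lambda^{-p}\le Cq\jb\xi^p .
\end{equation}

Each row $(j_1,j_2)$ of $J$ solves
\[
 \partial_tj_1=\lambda j_1+Hj_2,\qquad \partial_tj_2=-Hj_1-\lambda j_2 .
\]
Here $\lambda=1+O(\delta^2)$ and $|H|\le\min\{2a\jb\xi,2\delta^2\}$. Starting from $\|J_t\|\le e^t$, variation of constants gives, at time $\tau$,
\begin{gather*}
 J_{11}=(1+O(\eta))e^\tau,\qquad |J_{12}|+|J_{21}|\le CT^4a\jb\xi e^\tau,\\
 J_{22}=(1+O(\eta))e^{-\tau}+O\big(T^4a^2\jb\xi^2e^\tau\big).
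\end{gather*}
Using $ae^\tau=s^2\Lambda$ and~\eqref{Lambda}, we rewrite these as
\begin{gather*}
 aJ_{11}/s^2=(1+O(\eta))\Lambda,\qquad |J_{12}|+|J_{21}|\le\eta(1+\Lambda),\\
 s^2J_{22}/a=\sigma\xi+O\big(\eta(\jb\xi+\Lambda)\big).
\end{gather*}

We have $|\beta_\sigma|\le M$ and $|m_\sigma|+|n_\sigma|\le C\jb\xi M$. Hence~\eqref{exitdata}, \eqref{xiprime} and~\eqref{Lambda} yield
\begin{align*}
 s^{-1}\big(J_\tau b(Z_\tau)\big)_1&=\beta_\sigma+\sigma\Lambda n_\sigma+O\big(\eta(1+\Lambda)M\big),\\
 (s/a)\big(J_\tau b(Z_\tau)\big)_2&=-\xi\beta_\sigma+O\big(\eta(\jb\xi+\Lambda)M\big).
\end{align*}
To form $n\inn$ we add $\xi$ times the first line to the second. The terms $\xi\beta_\sigma$ cancel, and what remains is $n_\sigma+O(\eta(\jb\xi+\Lambda)M)$.

\emph{Step 2: expectations.}
Define
\[
 \Psi_{P'}(\xi)=s^{P'-1}\psi_{P'}(\xi/s)=\E|\xi+s\mathcal N|^{P'-1},\qquad \Psi=\Psi_p .
\]
Let $P'$ be as in~\eqref{moment}. Since $\psi_{P'}(\delta/a)=(1+O(\eta))(s/a)^{P'-1}$, that identity reads
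\begin{equation}\label{moment2}
 \E\big[e^{-P'\tau}\Lambda;\cG'\big]=(a/s^2)^{P'}\big(\Psi_{P'}(\xi)+O(\eta)\Psi(\xi)\big).
\end{equation}
Here $(a/s^2)^{P'}=(1+O(\vartheta))e^{-P'T}$. Integrating inside the expectation that defines $\Psi_{P'}$ gives
\begin{equation}\label{mass}
 \int_{-r}^r\Psi_{P'}=(1+O(\eta))\frac{2r^{P'}}{P'}=\frac{2+O(\vartheta)}{P'} .
\end{equation}
This and~\eqref{psibounds} prove~\eqref{Psi}.

Combining Step~1 with~\eqref{FKbox} and~\eqref{moment2}, we obtain
\begin{align}
 \beta\inn(\xi)&=\E\big[\Theta_\tau(\beta_\sigma+\sigma\Lambda n_\sigma);\cG'\big]+O\big(\eta M(1+\Psi(\xi))\big),\label{repbeta}\\
 n\inn(\xi)&=\E\big[\Theta_\tau n_\sigma;\cG'\big]+O\big(\eta M(\jb\xi+\Psi(\xi))\big).\label{repn}
\end{align}
Estimate~\eqref{S2} follows from~\eqref{repn} and~\eqref{Theta}. For~\eqref{S1}, use~\eqref{Theta} and $\E[|\Theta_\tau|\Lambda;\cG']\le Cq\Psi(\xi)$. Bound $|n_\sigma|$ by $CN$ when $|\xi|\le1$. When $|\xi|\ge1$, bound it by $C\jb\xi M$ and use~\eqref{Psi}.

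Finally, integrate~\eqref{repbeta} over $|\xi|\le r$. On this range $|\xi'|\le2r$, so $|n_\sigma-n_{e_\sigma}(0)|\le V$. This gives~\eqref{S3} with
\[
 Q_\pm=\int_{-r}^r\E\big[\Theta_\tau\Lambda;\ \cG',\ \sigma=\pm1\big]\,d\xi .
\]
The bound on $|Q_+|+|Q_-|$ follows from~\eqref{moment2} and~\eqref{mass} with $P'=p$. For $|\xi|\le r$ we also have $|H(Z_t)|\le2ar$, and hence $\Theta_\tau=e^{-P\tau}(1+O(rT^4))$. Under~\eqref{R}, the same two formulas with $P'=P$ therefore give the value of $Q_++Q_-$.
\end{proof}

\section{The field along an edge}\label{secEdge}

\begin{proof}[Proof of Proposition~\ref{ppnEdge}]
If $|\xi|\ge2a^{-9/10}$, the corresponding point of the exit section has $|H|\ge a^{1/10}$, and~\eqref{E2} follows from Lemma~\ref{lmaSup}. So we assume $|\xi|\le2a^{-9/10}$. Note that Proposition~\ref{ppnSaddle} gives the crude bound
\begin{equation}\label{crude}
 \sup_{\xi'}\big(|\beta\inn(\xi')|+|m\inn(\xi')|/\jb{\xi'}\big)\le CTM/\delta .
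\end{equation}

\emph{Step 1: pathwise estimates.}
Start from $Z_0=(\pi-\delta,a\xi/s)$, and let $\tau$ be the first time that $X=\delta$, capped at $2L+1$. Let $(\bar x_t,0)=\phi_{-t}(\pi-\delta,0)$. Then
\[
 \log\tan(\bar x_t/2)=L-t,\qquad s_t:=\sin\bar x_t=\sech(t-L),\qquad \dot s_t=-s_t\cos\bar x_t .
\]
In particular $\bar x_{2L}=\delta$. On $\cG$, estimate~\eqref{tube} shows that $Z_t=(\bar x_t,0)+O(a^c)$ for $t\le2L+1$. Hence $\tau=2L+O(a^c)$.

Put $\xi_t=s_tY_t/a$, and let $\xi'=sY_\tau/a$ be the coordinate of $Z_\tau$ on the entry section. On $\cG$ we have $H(Z_t)=(1+O(a^c))a\xi_t$ and $\xi'=(1+O(a^c))\xi_\tau$. By~\eqref{Hdrift},
\begin{equation}\label{xit}
 |\xi_t-\xi|\le T^6+O(a^c)|\xi| .
\end{equation}

Let $D_t=\mathrm{diag}(s_t,a/s_t)$ and $\widetilde J_t=D_0^{-1}J_tD_t$. Then
\[
 \partial_t\widetilde J_t=\widetilde J_t
 \begin{pmatrix}\lambda-\cos\bar x_t&-aH/s_t^2\\ Hs_t^2/a&\cos\bar x_t-\lambda\end{pmatrix},
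\]
with $\lambda$ and $H$ evaluated at $Z_t$. Put $R=|\xi|+T^6$. The diagonal entries of the last matrix are $O(a^c)$. The upper right entry is $O(a^c)/R$, because $aR=O(a^c)$. The lower left entry is $O(Rs_t^2)$, and $\int s_t^2\,dt\le2$. Conjugating by $\mathrm{diag}(1,R)$ and using Gronwall's inequality, we find
\begin{equation}\label{Jedge}
 \widetilde J_t=\begin{pmatrix}1+O(a^c)&O(a^c)/R\\ I_t+O(a^c)R&1+O(a^c)\end{pmatrix},
 \qquad I_t=\int_0^t\xi_{t'}s_{t'}^2\,dt'=O(R).
\end{equation}

We now multiply~\eqref{FK} by $D_0^{-1}$. The left side becomes $(\beta(\xi),m(\xi))$. On $\cG$, the components of $D_\tau^{-1}b(Z_\tau)$ are $\beta\inn(\xi')$ and $m\inn(\xi')$, up to factors $1+O(a^c)$. Also
\[
 D_t^{-1}F(Z_t)=\big(0,\ \rho_1(t)\rho_2(Y_t/\sqrt a)+O(a^c)\big).
\]
So the source contributes $\iota(0,f(\xi))+O(a^c\iota)$, where
\[
 f(\xi)=\E\Big[\int_1^2\Theta_t\,\rho_1(t)\rho_2(Y_t/\sqrt a)\,dt;\ \cG\Big].
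\]
Clearly $|f|\le C$. If $|\xi|\le2r$ and $t\le2$, then on $\cG$ we have $|Y_t|\le\sqrt a$ and $|\nabla H(Z_t)|\le C\delta$. Thus $|H(Z_t)|\le3ar$ by~\eqref{Hdrift}. Under~\eqref{R}, this gives $f(\xi)=1+O(\vartheta)$.

Suppose that $|\xi|\ge T^{10}$. Then $|\xi'-\xi|\le|\xi|/2$ on $\cG$, by~\eqref{xit}. In particular $q\jb{\xi'}^p\le Cqa^{-9p/10}=Cq^{1/10}$. Estimate~\eqref{E2} now follows from~\eqref{Jedge}, \eqref{S1} and~\eqref{S2}.

\emph{Step 2: reduction to a Gaussian process.}
Let $|\xi|\le T^{10}$. On $\cG$ we have $kw(H(Z_t))=\kappa\xi_t+O(a^c)$. By Step~1 and~\eqref{crude},
\begin{equation}\label{edgeFK}
 \begin{pmatrix}\beta(\xi)\\ m(\xi)-\iota f(\xi)\end{pmatrix}
 =\E\left[e^{-P\tau}e^{-i\kappa\int_0^\tau\xi_t\,dt}
 \begin{pmatrix}\beta\inn(\xi')\\ m\inn(\xi')+I_\tau\beta\inn(\xi')\end{pmatrix};\ \mathcal E\right]+O(a^cM).
\end{equation}
Here we have enlarged $\cG$ to the event $\mathcal E$ that $|\tau-2L|\le a^{c_0}$ and $\sup_{t\le\tau}|\xi_t|\le2T^{10}$, where $c_0>0$ is small and fixed. On $\mathcal E$ the integrand is at most $T^CM/\delta$, whatever the value of $\im P$.

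We compare $Z$ with the solution of
\begin{equation}\label{model}
 dX=-\sin X\,dt+\sqrt2a\,dW^1,\qquad dY=Y\cos\bar x_t\,dt+\sqrt2a\,dW^2,
\end{equation}
started at the same point. By~\eqref{tube}, on $\cG$ the process $Z$ stays within $a^{9/10}$ of $(\bar x_t,0)$ until time $2L+1$. In this tube the two drifts differ by $O(a^{9/5})$. By Girsanov's theorem, the relative entropy of the two laws, stopped on leaving the tube, is $O(La^{8/5})$. Pinsker's inequality then shows that the laws on $[0,2L+1]$ are $O(a^c)$ apart in total variation. So we may evaluate~\eqref{edgeFK} for the process~\eqref{model}.

For that process, $\tau$ depends only on $W^1$, while
\[
 d\xi_t=\sqrt2\,s_t\,dW_t^2 .
\]
By the Cauchy--Schwarz inequality, the second restriction in $\mathcal E$ can now be dropped, with error $O(a^cM)$.

Given $\tau$, the vector $(\xi',\int_0^\tau\xi_t\,dt,I_\tau)$ is Gaussian. Its mean and covariance are within $O(a^c)$ of their values for $\tau=2L$, and the variance of $\xi'$ is close to $4$. Conditioning on $\xi'$ expresses the expectation as an integral of the entry profiles against explicit Gaussian kernels, which depend smoothly on this mean and covariance. By~\eqref{crude}, we may therefore replace $\tau$ by $2L$ everywhere except in $e^{-P\tau}$, with error $O(a^cM)$. That factor comes out as
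\[
 \zeta=\E\big[e^{-P\tau};\ |\tau-2L|\le a^{c_0}\big].
\]
Thus $|\zeta|\le1$. Under~\eqref{R} we have $|P|L\le C\vartheta$, so $\zeta=1+O(\vartheta)$.

\emph{Step 3: the Gaussian integral.}
Define
\[
 G_0=\int_0^{2L}d\xi_t,\qquad G_1=\int_0^{2L}(t-L)\,d\xi_t,\qquad G_2=\int_0^{2L}\tanh(t-L)\,d\xi_t .
\]
For $\tau=2L$ we have $\xi'=\xi+G_0$. Integration by parts gives
\[
 \int_0^{2L}\xi_t\,dt=L(\xi+\xi')-G_1,\qquad I_{2L}=(\xi+\xi')\tanh L-G_2 .
\]
Since $s_t$ is even about $t=L$, the variable $G_0$ is independent of $(G_1,G_2)$. Up to errors $O(\delta^2L^2)$, we have $\tanh L=1$ and
\begin{gather*}
 \E G_0^2=2\int_\R\sech^2t\,dt=4,\qquad \E G_1^2=2\int_\R t^2\sech^2t\,dt=\frac{\pi^2}3,\\
 \E G_1G_2=2\int_\R t\tanh t\,\sech^2t\,dt=2 .
\end{gather*}
With the same accuracy,
\[
 \E e^{i\kappa G_1}=e^{-\pi^2\kappa^2/6},\qquad \E\big[G_2e^{i\kappa G_1}\big]=2i\kappa\,e^{-\pi^2\kappa^2/6}.
\]
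By~\eqref{crude}, these errors change~\eqref{edgeFK} by $O(\eta M)$. We conclude that $\beta=\cK\beta\inn+O(\eta M)$, and that
\begin{align*}
 m(\xi)&=\zeta\int g(\xi-\xi')e^{-i\kappa L(\xi+\xi')}
 \Big(m\inn(\xi')+(\xi+\xi'-2i\kappa)\beta\inn(\xi')\Big)d\xi'\\
 &\qquad+\iota f(\xi)+O(\eta M).
\end{align*}
Subtracting $\xi\beta(\xi)$ and recalling~\eqref{profiles} gives~\eqref{E1}.
\end{proof}

\appendix
\section{A formal comparison with the $\alpha$-effect}\label{secFormal}

The following calculation is formal and is not used in any proof. It checks the constants in the saddle and edge relations against a known value in the opposite regime, where $\kappa T$ and $PT$ are small.

Take $\iota=0$ and $S^*b=\chi(S)b$. In this regime we replace $\Theta_\tau$ by $1$, $\Psi_P$ by $2/P$ times the Dirac mass at zero, and $\cK$ by convolution with $g$. Away from $\xi=0$ we have $\sigma=\sgn\xi$. Put $\mathcal R\varphi=g*(i\sgn(\cdot)\varphi)$. Then~\eqref{repbeta}, \eqref{repn} and~\eqref{E1} become
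\[
 \beta=\mathcal R\beta+\frac{2i\,n(0)}P\,g,\qquad n=\mathcal Rn-2i\kappa\beta .
\]
Solving for $n(0)$ gives
\[
 P=4\kappa\sum_{j\ge0}(j+1)(\mathcal R^jg)(0).
\]

Now $(\mathcal R^jg)(0)$ equals $i^j(8\pi(j+1))^{-1/2}$ times the expected product of the signs of the $j$ interior points of a Gaussian random walk bridge. By Sparre Andersen's theorem, the number of positive points is uniform on $\{0,\dots,j\}$. The expected product is therefore $1/(j+1)$ for even $j$, and zero for odd $j$. Hence
\[
 P=\kappa\sqrt{\frac2\pi}\sum_{l\ge0}\frac{(-1)^l}{\sqrt{2l+1}}\approx0.533\,Kk\sqrt\eps .
\]
This is Soward's value of the $\alpha$-effect~\cite{Sow87}. When $\kappa T$ is large, each application of $\mathcal R$ acquires the small factor $e^{-PT}$. Only the first term of the series survives, which accounts for the constant $\sqrt{2/\pi}$ in~\eqref{dispersion}.

\end{document}
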